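\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\numberwithin{equation}{section}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{definition}[proposition]{Definition}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\mQ}{\mathcal{Q}}
\newcommand{\mR}{\mathcal{R}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\mW}{\mathcal{W}}
\newcommand{\mX}{\mathcal{X}}
\newcommand{\mZ}{\mathcal{Z}}
\DeclareMathOperator{\Proj}{Proj}
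\DeclareMathOperator{\ord}{ord}

\title{Connecting Calabi--Yau varieties by semi-log canonical degenerations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, in every dimension, the Stanley--Reisner schemes of PL homeomorphic complexes are deformation equivalent through unions of toric varieties. We also show that a maximal degeneration of Calabi--Yau manifolds with primitive vanishing torus has a Stanley--Reisner limit. Hence every simply connected Calabi--Yau threefold with such a degeneration is connected to the quintic by flat projective families of semi-log canonical Calabi--Yau varieties, and all toric Calabi--Yau hypersurfaces of a given dimension are connected in the same way.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The ground field is $\bC$. By an \emph{slc Calabi--Yau variety} we mean a connected projective Gorenstein scheme with semi-log canonical singularities and trivial dualizing sheaf. It may be reducible. A \emph{Calabi--Yau manifold} is a smooth one.

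\begin{definition}
Two slc Calabi--Yau varieties are \emph{slc equivalent} if they are joined by a finite chain of flat projective families over connected curves, all of whose fibers are slc Calabi--Yau varieties.
\end{definition}

The polarization may change along the chain, but no birational modification is allowed.

Reid \cite{Rei87} asked whether Calabi--Yau threefolds of different topological types fit into one connected family. We study this connectedness problem for slc equivalence, in arbitrary dimension. For a finite simplicial complex $\Delta$, let $\bP(\Delta)$ be its projective Stanley--Reisner scheme, the union of the coordinate subspaces indexed by the faces of $\Delta$. We call a polyhedron a \emph{homology manifold} if it is a connected closed oriented rational homology manifold.

\begin{theorem}\label{main1}
Let $\Delta$ and $\Delta'$ be PL homeomorphic finite simplicial complexes. Then $\bP(\Delta)$ and $\bP(\Delta')$ are joined by a chain of flat projective families whose fibers are unions of toric varieties glued along orbit closures. If $\Delta$ is a homology manifold, then $\bP(\Delta)$ and $\bP(\Delta')$ are slc equivalent.
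\end{theorem}

\begin{remark}
Reid's question is usually posed for extremal transitions, which combine a birational contraction with a smoothing (see \cite{Gro97}). In that form, connectedness is known for explicit classes of threefolds, such as complete intersections in products of projective spaces \cite{GH88,Wan18} and toric hypersurfaces \cite{KS00}; see also \cite{AGNT26}. Hartshorne's theorem \cite{Har66} uses only flat families, but it fixes the Hilbert polynomial and passes through non-reduced schemes. Deformations of a single $\bP(\Delta)$ are studied in \cite{AC10}. Theorem \ref{main1} imposes no numerical condition and uses no classification. For example, it connects all toric Calabi--Yau hypersurfaces of any given dimension (Corollary \ref{toric}).
\end{remark}

To apply this to Calabi--Yau manifolds with no given toric description, we need the following notions.

\begin{definition}\label{def:deg}
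A \emph{degeneration} is a smooth projective family of Calabi--Yau $n$-folds $X_t$ over a punctured smooth curve $C\setminus 0$. A \emph{limit} is an slc Calabi--Yau variety $X$ which is the central fiber of a flat projective extension $\mX$ of the family, after a finite base change.

The degeneration is \emph{maximal} if $n+1$ lc places of $(\mX,X)$ meet at a point of a log resolution of this pair. Near such a point we have $t=u_0^{a_0}\cdots u_n^{a_n}$, and a connected component of $X_t\cap\{|u_i|=r_i\}$ is called a \emph{vanishing torus}. A maximal degeneration is \emph{primitive} if its vanishing tori are primitive in $H_n(X_t,\bZ)/\mathrm{torsion}$.
\end{definition}

Maximality is equivalent to maximal unipotency of the monodromy on $H^n$, after a base change \cite{NX16}. The vanishing torus is the expected fiber of the SYZ fibration (cf. \cite{NXY19}). It is primitive exactly when some $n$-cycle has intersection number one with it, as a section of that fibration would.

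\begin{theorem}\label{main2}
Every primitive maximal degeneration of Calabi--Yau $n$-folds $X_t$ has a limit of the form $\bP(\Delta)$, where $\Delta$ is a homology $n$-manifold and $\pi_1(\Delta)$ is a quotient of $\pi_1(X_t)$. The PL type of $\Delta$ determines the slc equivalence class of $X_t$. In particular, every simply connected Calabi--Yau threefold with a primitive maximal degeneration is slc equivalent to the quintic.
\end{theorem}

\begin{remark}
Theorem \ref{main2} does not assume a toric degeneration in the sense of \cite{GS06}. We do not prove the original form of Reid's conjecture, which concerns conifold transitions. We also leave open the non-primitive case, and the PL type of $\Delta$ when $n\geq 4$.
\end{remark}

\section{Preliminaries}

This section collects what we need about unions of toric varieties and about lc centers. We follow \cite{Kol13} for singularities of pairs.

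\subsection{Integral polyhedra}

A \emph{complex} $\mP$ is a finite regular cell complex in which each cell $\sigma$ is a rational polytope, given up to translation, in the real span of a lattice of rank $\dim\sigma$. Faces carry the induced lattices. An \emph{integral polyhedron} $M$ is a complex taken up to subdivision, and \emph{integral cones} are defined in the same way. All subdivisions, points and constants chosen in this context are rational.

We write $\lambda M$ for the result of dilating all cells by $\lambda>0$ and keeping the lattices. A continuous function on $M$ is \emph{integral} if it is rational affine, with integral linear part, on each cell of some subdivision. A simplicial complex $\Delta$ gives an integral polyhedron $|\Delta|$ made of standard simplices. A triangulation $\Delta$ of $M$ is \emph{unimodular} if it identifies some $\lambda M$ with $|\Delta|$.

Dilate $\mP$ so that its cells are lattice polytopes, and let $R(\sigma)$ be the graded semigroup ring of the cone over $\sigma$. Put
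$$R(\mP):=\varprojlim_\sigma R(\sigma),\qquad X(\mP):=\Proj R(\mP)$$
(cf. \cite{Ale02}). The ring $R(\mP)$ has a basis $\theta_p$ indexed by the lattice points of the cone over $\mP$. The scheme $X(\mP)$ is glued from the toric varieties $X_\sigma$ along the standard embeddings of orbit closures, and its structure sheaf is $\varprojlim\mO_{X_\sigma}$. Thus \emph{it depends only on the normal fans of the cells and their incidences}. We have $X(|\Delta|)=\bP(\Delta)$.

A subdivision of $\mP$ is \emph{regular} if its cells are the domains of linearity of a continuous function which is convex on each cell of $\mP$.

\begin{lemma}\label{subdivision}
\begin{enumerate}
\item Every subdivision of $\mP$ is refined by a regular unimodular triangulation of $\mP$.
\item If $\mQ$ is a regular subdivision of $\mP$, there is a flat projective family over $\bA^1$ with central fiber $X(\mQ)$ and all other fibers $X(\mP)$.
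\item If $\mP$ is a homology manifold, then $X(\mP)$ is an slc Calabi--Yau variety.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A composite of regular subdivisions is regular. The barycentric subdivision is regular and embeds in a simplex. A function $\sum|\ell_i|$, for suitable affine functions $\ell_i$ on this simplex, gives a regular subdivision refining the given one. Now apply the Knudsen--Mumford--Waterman theorem \cite[Chapter III]{KKMS73}, which says that every complex has a regular unimodular triangulation.

(2) Scale the convex function $\psi$ so that its homogeneous extension is integral on lattice points. Filter $R(\mP)$ by the spans of $\{\theta_p\mid\psi(p)\leq j\}$. The associated graded ring is $R(\mQ)$, and the Rees algebra gives the family.

(3) By (1) and (2), $X(\mP)$ degenerates to $\bP(\Delta)$ for a triangulation $\Delta$. The latter is Cohen--Macaulay by Reisner's criterion, hence so is $X(\mP)$. Each cell of codimension one lies on two maximal cells, so $X(\mP)$ is nodal in codimension one. The orientation gives toric volume forms on the components with opposite residues. They generate the dualizing sheaf in codimension one, hence everywhere. Finally, the normalization is a union of toric pairs, which are lc.
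\end{proof}

Any two complexes $\mP_1,\mP_2$ representing $M$ are joined by families as in (2). Indeed, choose a regular subdivision $\mQ_1$ of $\mP_1$ refining $\mP_2$, and then a regular subdivision $\mQ_2$ of $\mP_2$ refining $\mQ_1$. Then $\mQ_2$ is also a regular subdivision of $\mQ_1$. This justifies the next definition.

\begin{definition}
We write $M\sim M'$ if the associated schemes are joined by a chain of flat projective families over $\bA^1$, each of whose fibers is $X(\mQ)$ for a complex $\mQ$ PL homeomorphic to $M$.
\end{definition}

Clearly $M\sim\lambda M$.

\subsection{Limits and their centers}

Fix a maximal degeneration. Limits exist by \cite{Fuj11b}. We always polarize a limit $X$ by the restriction $L$ of a relatively ample line bundle on $\mX$, and we freely replace $L$ by a power. We use the following results of \cite{KK10}. Unions of lc centers are Du Bois, hence seminormal. In a flat projective family of Du Bois schemes over a connected base, if one fiber is Cohen--Macaulay then all are. Slc schemes are also Du Bois \cite[Chapter 6]{Kol13}.

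\begin{lemma}\label{limit}
Let $X'$ be the central fiber of a test configuration of a limit $(X,L)$. If $X'$ is slc and $\omega_{X'}\cong\mO_{X'}$, then $X'$, with its induced polarization, is again a limit.
\end{lemma}

\begin{proof}
By the above, $X'$ is Cohen--Macaulay, hence Gorenstein. Embed everything by a high power of $L$. In the product of the base curve with the Hilbert scheme, consider the irreducible set of pairs $(t,g\cdot X_t)$ with $t\neq0$ and $g\in\mathrm{PGL}$. Its closure contains all $(0,g\cdot X)$, hence also $(0,X')$. A curve in the closure which passes through $(0,X')$ and meets this set in a dense subset gives the required family.
\end{proof}

The pair $(\mX,X)$ is lc by inversion of adjunction, and $K_\mX+X\sim0$ near $X$. We call its lc centers the \emph{centers} of $X$. They are the components of $X$ and the images of the lc centers of $(X^\nu,D)$, where $X^\nu$ is the normalization and $D$ is the conductor. An intersection of centers is a union of centers, and a center is normal away from the smaller centers \cite[Theorem 9.1]{Fuj11a}.

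A \emph{source} of a center $Z$ is a stratum $S$ of a dlt modification of $(X^\nu,D)$ which is minimal among the strata mapping onto $Z$. By adjunction it carries a reduced boundary $D_S$ such that $(S,D_S)$ is dlt and $K_S+D_S\sim0$.

\begin{theorem}[{\cite[4.40, 4.42, 4.45]{Kol13}}]\label{sources}
Let $S$ be a source of $Z$.
\begin{enumerate}
\item The pair $(S,D_S)$ is unique up to crepant birational equivalence over $Z$.
\item The algebraic closure of $\bC(Z)$ in $\bC(S)$ is Galois over $\bC(Z)$. Each element of the Galois group is induced by a crepant birational self-map of $(S,D_S)$.
\item For a center $Z'\subset Z$, each irreducible component of its preimage in $Z^\nu$ is the image of a stratum of $S$.
\item Since the degeneration is maximal, $S$ has a zero-dimensional stratum.
\end{enumerate}
\end{theorem}

A \emph{place of $S$} is a monomial valuation with non-negative rational weights at a stratum of $(S,D_S)$. The trivial valuation is allowed. A \emph{place of $Z$} is the restriction to $\bC(Z)$ of a place of its source. By (2), any extension of a place of $Z$ to a finite extension of $\bC(Z)$ inside $\bC(S)$ is the restriction of a place of $S$.

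\section{PL invariance}

Our goal here is Theorem \ref{main1}. The idea is that local modifications of an integral polyhedron can be added to one another, and can also be rescaled without changing the variety. These two properties together force them to be trivial.

A \emph{gauge} on an integral cone $V$ is a homogeneous piecewise linear function $r$ which is positive away from the apex. We write $V_{\leq s}$ for $\{r\leq s\}$, and similarly $V_{<s}$ and $V_{=s}$.

\begin{lemma}\label{rescale}
Suppose that $V_{\leq1}\subset M$ and that $V_{<1}$ is open in $M$. Let $0<s<1$, and let $B$ be an integral polyhedron containing $V_{=s}$. For $0<\lambda<1/s$, let $M_\lambda$ be obtained from $M$ by replacing $V_{\leq\lambda s}$ with $\lambda B$. Then $M_\lambda\sim M_1$.
\end{lemma}

\begin{proof}
Triangulate $M\setminus V_{<1}$ and $B$ so that the induced triangulations of $V_{=1}$ and $V_{=s}$ come from the same subdivision of $V$ into simplicial cones. Cut the collar $\{\lambda s\leq r\leq1\}$ along these cones. The normal fans of the resulting truncated cones do not depend on $\lambda$, and neither do those of the cells of $\lambda B$. So the associated schemes are all isomorphic.
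\end{proof}

Let $\mA(V)$ be the group of compactly supported integral functions on $V$. A homothety $\phi$ with ratio $\mu>0$ acts on it by $(\phi f)(\phi x)=\mu f(x)$. For homotheties centered at the apex we write $f_\lambda(x)=\lambda f(x/\lambda)$. The next lemma rests on the polynomial behavior of dilations, as in McMullen's polytope algebra \cite{McM89}.

\begin{lemma}\label{coinvariants}
The group $\mA(\bR^k)$ is generated by the elements $\phi f-f$, where $f\in\mA(\bR^k)$ and $\phi$ is a homothety of $\bR^k$.
\end{lemma}

\begin{proof}
If $k=0$, then $f=f_2-f$. Let $k>0$, and write $[f]$ for the class of $f$ modulo these elements. A translation is a product of two homotheties, so translates have the same class.

After a dilation, $f$ is linear on the simplices of a unimodular lattice triangulation of a cube, and vanishes on and outside the boundary of the cube. Its values at the vertices are then integers. Order the vertices. For $m\geq1$, use barycentric coordinates $x_i$ with sum $m$ on each dilated simplex, and cut it by the hyperplanes $x_i+x_{i+1}+\dots+x_j\in\bZ$. This is the edgewise subdivision, which is again a unimodular lattice triangulation. Let $\eta_p$ be the hat function of its vertex $p$. Then $f_m=\sum_pf_m(p)\eta_p$.

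Let $\sigma$ be a $d$-simplex which is not contained in the boundary of the cube. For $p$ in the relative interior of $m\sigma$, the function $\eta_p$ is a translate of a function $\eta_\sigma$ independent of $p$ and $m$. There are $\binom{m-1}{d}$ such points, and each barycentric coordinate has average $m/(d+1)$ on them. Hence for all $m\geq1$,
$$[f]=[f_m]=\sum_\sigma\binom{m}{\dim\sigma+1}\Big(\sum_{v\in\sigma}f(v)\Big)[\eta_\sigma]=:P(m).$$
We have $P(0)=0$ and $\sum_{m=0}^{k+2}(-1)^m\binom{k+2}{m}P(m)=0$. Therefore $[f]=0$.
\end{proof}

For an integral function $h\geq0$ on an integral polyhedron $G$, put
$$W_h:=\{(x,y)\in G\times\bR\mid 0\leq y\leq h(x)\}.$$
The shear $(x,y)\mapsto(x,y+g(x))$ preserves lattices, so
\begin{equation}\label{stack}
\text{$W_{g+h}$ is obtained by stacking $W_h$ on top of $W_g$.}
\end{equation}
Such shears also underlie the mutations of \cite{Ilt12}.

\begin{definition}
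A \emph{lens} in $M$ is a subpolyhedron which, after a dilation, is the join $|[a,b]*\Lambda|$ of an edge with a simplicial complex $\Lambda$, such that the complement of $\Sigma:=|\{a,b\}*\Lambda|$ in it is open in $M$. Here $\{a,b\}$ denotes two points.
\end{definition}

In barycentric coordinates, the map $(x,y)\mapsto x+y(a-b)$ identifies the lens with $W_{x_b}$ over $|b*\Lambda|$. To \emph{double} the lens is to replace it with $W_{2x_b}$.

\begin{proposition}\label{lens}
If $M'$ is obtained from $M$ by doubling a lens, then $M'\sim M$.
\end{proposition}

\begin{proof}
Fix $n$ and consider polyhedra of dimension at most $n$. By descending induction on $k\geq0$, we prove the assertion for lenses such that $\Lambda$ is PL homeomorphic to a join $\bS^{k-1}*\Lambda'$. Here $\bS^{-1}=\emptyset$, so $k=0$ is the general case. For $k\geq n$ there are no such lenses. Assume the assertion for $k+1$.

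\textbf{Step 1.} Let $V=\bR^k\times V'$, where $V'$ is an integral cone, and let $r$ be a gauge on $V$. A \emph{box} in an integral polyhedron $Q$ is a subpolyhedron $V_{\leq1}\times[0,\delta]$ such that $V_{<1}\times(0,\delta)$ is open in $Q$. For $f\in\mA(V)$ supported in $V_{<1}$ with $f>-\delta$, let $Q(f)$ be obtained by replacing the box with $W_{\delta+f}$. By \eqref{stack}, this modification can be carried out in any horizontal slice of the box of thickness greater than $\max(-f)$. We claim that
\begin{equation}\label{box}
Q(h)\sim Q\quad\text{for every $h\geq0$ supported in $V_{<1}$.}
\end{equation}

The box is the unit ball of a gauge on the cone $V\times\bR$ with apex $(0,\delta/2)$. The modification by $h$ can be carried out in a smaller concentric ball. So Lemma \ref{rescale} gives $Q(h)\sim Q(h_\lambda)$ for $0<\lambda\leq1$.

Call $f\in\mA(V)$ \emph{negligible} if for every $g\in\mA(V)$ we have $Q(g_\lambda+f_\lambda)\sim Q(g_\lambda)$ for all sufficiently small $\lambda$. Negligible functions form a subgroup. To prove \eqref{box}, it suffices to show that this subgroup is all of $\mA(V)$.

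\textbf{Step 2.} Let $\phi$ be a homothety of $V$ with center $c\in\bR^k$, and let $f,g\in\mA(V)$. For small $\lambda$, carry out the modification by $(g-f)_\lambda$ in the lower half of the box. Carry out the one by $f_\lambda$ in a ball of radius $O(\lambda)$ around $(\lambda c,3\delta/4)$. The result is $Q(g_\lambda)$. Rescaling this ball replaces $f_\lambda$ with $(\phi f)_\lambda$. By Lemma \ref{rescale}, $\phi f-f$ is negligible.

Next suppose that $f$ vanishes on $\bR^k\times0$. Take a unimodular triangulation of a large ball in $V$ on whose simplices $f$ is linear. Then $f$ is an integer combination of the primitive integral hat functions $\eta$ of vertices $p\notin\bR^k\times0$. The link of such a vertex is a join with $\bS^k$, because the radial direction of $V'$ gives one more linear factor. For small $\lambda$, the upper half of the box in $Q(g_\lambda)$ contains a copy of the lens $W_{\eta_\lambda}$ over the support of $\eta_\lambda$. Doubling it gives $Q(g_\lambda+\eta_\lambda)$. By the induction hypothesis $\eta$ is negligible, and hence so is $f$.

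The restriction $\mA(V)\to\mA(\bR^k)$ commutes with homotheties centered in $\bR^k$. It is surjective, since $f\geq0$ extends as $\max(0,f-r')$ for an integral gauge $r'$ on $V'$. We have just seen that its kernel is negligible. By Lemma \ref{coinvariants}, every element of $\mA(V)$ is negligible. This proves \eqref{box}.

\textbf{Step 3.} Consider a lens in $M$ with $\Lambda\cong\bS^{k-1}*\Lambda'$, dilated to standard size. For an integral function $H\geq0$ on $\Sigma$, let $M[H]$ be obtained by inserting $W_H$ along $\Sigma$, between the lens and the rest of $M$. Then $M[0]=M$ and $M[x_b]=M'$.

Let $v_1,\dots,v_N$ be the vertices of $\Sigma$, and fix $0<c<1/N$. Put $U_j=K\sum_{i\leq j}\max(0,x_{v_i}-c)$, where the integer $K$ is so large that $U_N\geq1$. The integral functions
$$h_j:=\min(x_b,U_j)-\min(x_b,U_{j-1})$$
are non-negative and have sum $x_b$. Moreover $h_j$ is supported in $\{x_{v_j}\geq c\}$. It suffices to show that $M[H+h_j]\sim M[H]$ for every $H\geq0$.

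Put $v=v_j$, and let $V$ be the tangent cone of $\Sigma$ at $v$. As $\Sigma\cong\bS^k*\Lambda'$, the link of $v$ is PL homeomorphic to a join $\bS^{k-1}*\Lambda''$. PL homeomorphic complexes are related by stellar subdivisions and their inverses. A stellar subdivision of the link corresponds to subdividing a unimodular cone at the sum of its generators, which does not change the integral cone. Hence $V\cong\bR^k\times V'$ as integral cones.

The set $G=\{x\in\Sigma\mid x_v\geq c/2\}$ is the unit ball of a gauge on $V$. Consider the map
$$G\times[0,c/8]\to|[a,b]*\Lambda|,\qquad(x,y)\mapsto z=x+y(a+b-2v).$$
We recover $y$ as $\min(z_a,z_b)$ if $v\in\Lambda$, as $z_a$ if $v=b$, and as $z_b$ if $v=a$. So the map is a lattice-preserving embedding, and it defines a box in $Q=M[H]$ with bottom $G$. By \eqref{stack}, $M[H+h_j]=Q(h_j)$. Now \eqref{box} completes the induction.
\end{proof}

\begin{theorem}\label{PL}
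If $M$ and $M'$ are PL homeomorphic integral polyhedra, then $M\sim M'$.
\end{theorem}

\begin{proof}
By Lemma \ref{subdivision}(1) we may assume that $M=|\Delta|$ and $M'=|\Delta'|$. By Alexander's theorem (\cite{Ale30}, see also \cite{LN16}), $\Delta$ and $\Delta'$ are related by a sequence of edge subdivisions and their inverses. The star of an edge is a lens. Subdividing the edge, and making the new simplices standard, doubles this lens. So Proposition \ref{lens} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Apply Theorem \ref{PL} and Lemma \ref{subdivision}(3).
\end{proof}

\section{Limits with a torus action}

We now construct, for any maximal degeneration, a limit on which a torus acts with finitely many orbits.

For a reduced projective scheme $A$ with a line bundle $L$, put $R(A)=\bC\oplus\bigoplus_{m>0}H^0(A,L^m)$. A finite set of $\bZ$-valued valuations $w$ on function fields of subvarieties of $A$ defines a function $\chi(s)=\min_ww(s)$ and a Rees algebra
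$$\mR(A):=\bigoplus_{m\geq0}\bigoplus_{j\in\bZ}\{s\in R(A)_m\mid\chi(s)\geq j\}\,t^{-j}.$$
Multiplying all the valuations by a positive integer $d$ amounts to the base change $t\mapsto t^d$. We do this without comment to clear denominators.

The first lemma is a variant of the finite generation theorem of Chen and Zhou for an lc place of a complement on an lc Fano pair \cite{CZ21}. For several places, see \cite{ABB23,BL26}. We include a proof because our line bundle is only semiample.

\begin{lemma}\label{fg}
Let $Z$ be a center of a limit. For any non-empty finite set of places of $Z$, the algebra $\mR(Z^\nu)$ is finitely generated.
\end{lemma}

\begin{proof}
Let $S$ be a source of $Z$. Choose places $w_1,\dots,w_r$ of $S$ which induce exactly the extensions of the given places to the algebraic closure of $\bC(Z)$ in $\bC(S)$. Then $\mR(Z^\nu)$ is the ring of Galois invariants of $\mR(S)$, so it suffices to treat $\mR(S)$.

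The valuation $\sum f_jt^j\mapsto\min_j(w_i(f_j)+j)$ is $\ord_{E_i}$ for an lc place $E_i$ of $(S\times\bA^1,D_S\times\bA^1+S\times0)$. Let $(\mS,\Gamma)$ be a $\bQ$-factorial dlt modification on which all $E_i$ appear. Let $F$ be the sum of the other components of the central fiber $\mS_0$. The values $w_i(s)$ for $0\neq s\in R(S)_m$ are bounded linearly in $m$. Hence, for $l\gg0$, $\mR(S)$ is the section ring of $L+lF$ on $\mS$. As $\mS_0$ is principal, $lF\sim-G$ for an effective divisor $G$ whose support is all of $\mS_0$.

Let $H\sim_\bQ L$ be general and let $0<\epsilon\ll1$. The pair $(\mS,\Gamma-\epsilon G+\epsilon H)$ is dlt and has no lc center contained in $\mS_0$. Its log canonical divisor is $\bQ$-linearly equivalent to $\epsilon(L-G)$, which is semiample over $\bA^1\setminus0$. A dlt pair which has a good minimal model over an open subset of the base meeting the images of all its lc centers has one over the whole base \cite[Theorem 1.1]{HX13}. So the section ring is finitely generated.
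\end{proof}

Suppose that a torus $T$ acts on a limit $(X,L)$. All centers are $T$-invariant. We compute sources on a $T$-equivariant dlt modification, so all places are $T$-invariant as well. The \emph{complexity} of a center $Z$ is the transcendence degree of $\bC(Z)^T$. We call $Z$ \emph{toric} if its complexity is zero. The volume form of a source is $T$-invariant, since it has a non-zero residue at a zero-dimensional stratum.

\begin{lemma}\label{toricsource}
The source $S$ of a toric center $Z$ has a dense $T$-orbit.
\end{lemma}

\begin{proof}
Choose a subtorus $T'\subset T$ which maps onto the open orbit of $Z$ with finite fibers. Let $F$ be a component of a fiber of $S\to Z$ over that orbit. Since $D_S$ is invariant and does not dominate $Z$, the map $T'\times F\to S$ is \'etale and misses $D_S$. Thus $F$ is projective with canonical singularities. The volume form of $S$ pulls back to the product of the invariant form of $T'$ and a generator of $\omega_F$. The quasi-monomial lc places of this product form have rational rank at most $\dim T'$. By Theorem \ref{sources}(4), one of them has rational rank $\dim S$. So $F$ is a point.
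\end{proof}

\begin{proposition}\label{torus}
Every maximal degeneration has a limit $(X,L)$ on which a torus acts with finitely many orbits.
\end{proposition}

\begin{proof}
Start with any limit and the trivial torus. Given $(X,L)$ with a $T$-action, we construct a limit with a $T\times\bC^*$-action for which the maximal complexity of a component is smaller, unless it is already zero. This suffices.

We will choose a non-empty finite set $\mW(Z)$ of places of each center $Z$. We define $\mR(Z^\nu)$ using $\mW(Z)$, and write $\chi_Z$ for the corresponding minimum. For a union $A$ of centers, we define $\mR(A)$ using all $\mW(Z)$ with $Z\subset A$. We enlarge $A$ one center at a time, keeping the following properties.
\begin{enumerate}
\item[(a)] $\mR(A)$ is finitely generated, and $\mR(Z^\nu)$ is finite over it for every center $Z\subset A$.
\item[(b)] $\chi_Z(s)\leq\chi_{Z'}(s)$ for centers $Z'\subset Z\subset A$.
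\item[(c)] If $Z\subset A$ is not toric, every $w\in\mW(Z)$ is non-trivial on $\bC(Z)^T$.
\end{enumerate}
To begin, let $A$ be the union of the toric centers, each with only the trivial valuation.

\textbf{Step 1.} Let $Z$ be a center of minimal dimension not contained in $A$, and let $B\subset Z^\nu$ be the reduced preimage of $A\cap Z$. It is non-empty, since minimal centers are points. We may assume that $R(Z^\nu)\to R(B)$ is surjective.

Each component $V$ of $B$ is finite over a center $Z'\subset A$. Define $\mR(B)$ using, for all $V$, all extensions $w'$ to $\bC(V)$ of all $w\in\mW(Z')$. Suppose that $s\in R(V)_m$ has $w'(s)\geq j$ for all these $w'$ on $V$. Then the $i$-th coefficient of its characteristic polynomial over $\bC(Z')$ lies in $R(Z'^\nu)_{im}$ and has $\chi_{Z'}\geq ij$. So $st^{-j}$ is integral over $\mR(Z'^\nu)$. By (a) and finiteness of integral closure, $\mR(B)$ is finite over $\mR(A)$.

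\textbf{Step 2.} We lift each $w'$ to a place of $Z$. Let $S$ be a source of $Z$. By Theorem \ref{sources}(3) there is a minimal stratum $S'\subset S$ mapping onto $V$. It is a source of $Z'$, so $w'$ is the restriction of a place $\hat w$ of $S'$. We take $\hat w$ trivial if $Z'$ is toric. Choose positive rational weights $\xi$ on the components of $D_S$ containing $S'$. The weights $\hat w+N\xi$ define a place of $S$, and we let $w_N$ be its restriction to $\bC(Z)$. For $s\in R(Z^\nu)_m$ we have
\begin{equation}\label{lift}
w_N(s)\leq w'(s|_V).
\end{equation}
If $s|_V\neq0$, equality holds for $N\gg0$. Otherwise $w_N(s)\to\infty$.

We can make $w_N$ non-trivial on $\bC(Z)^T$. If $Z'$ is not toric, then by (c) there are semi-invariant sections on $Z'$ of the same degree and weight with different values under $w$. In high degree they lift to semi-invariant sections on $X$, and the ratio of the lifts has non-zero value under $w_N$ for $N\gg0$.

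If $Z'$ is toric, take a non-constant $f\in\bC(Z)^T$, and first give $\xi$ real weights which are linearly independent over $\bQ$. Its residue field is then $\bC(S')$. If $\xi(f)=0$, the residue of $f$ is $T$-invariant, so it is a constant $c$ by Lemma \ref{toricsource}, and $\xi(f-c)>0$. In either case $\xi$ is non-zero on some invariant function. This remains true for nearby rational weights.

Let $\mW(Z)$ consist of these $w_N$, with $N\gg0$. Then (c) holds, and (b) follows from \eqref{lift}. Also by \eqref{lift}, restriction defines a map $\mR(Z^\nu)\to\mR(B)$. It is surjective for $N\gg0$, as one sees by lifting finitely many generators of $\mR(B)$.

Since $A\cup Z$ is seminormal and $Z$ is normal away from $A$, we have $R(A\cup Z)=R(A)\times_{R(B)}R(Z^\nu)$. Hence
$$\mR(A\cup Z)=\mR(A)\times_{\mR(B)}\mR(Z^\nu).$$
The first map to $\mR(B)$ is finite and the second is surjective. So both factors are finite over the fiber product, which is therefore finitely generated by the Artin--Tate lemma. This proves (a) for $A\cup Z$.

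\textbf{Step 3.} We eventually reach $A=X$. Let $\mZ=\Proj\mR(X)\to\bA^1$, with central fiber $X'$. It is a $T$-equivariant test configuration. The fiber $X'$ is reduced because $\chi(s^k)=k\chi(s)$. Thus $\mZ$ is $S_2$, and is regular at the generic points of $X'$. Its normalization is the disjoint union of the $\Proj\mR(Y^\nu)$ over the components $Y$ of $X$. So each component of $X'$ is the divisor attached, as in Lemma \ref{fg}, to some $w\in\mW(Y)$.

We check the singularities by a crepant comparison with the product, as in \cite{CZ21}. Let $\Omega$ generate $\omega_X$. Since the $w$ are lc places, $\Omega\wedge dt/t$ has a simple pole along every component of $X'$. It therefore generates $\omega_\mZ(X')$. The normalization of $(\mZ,X')$ is then crepant birational over $\bA^1$ to $(X^\nu\times\bA^1,D\times\bA^1+X^\nu\times0)$, so $(\mZ,X')$ is slc. By adjunction \cite[Theorem 2.3]{Kol23}, $X'$ is slc with trivial dualizing sheaf. It is a limit by Lemma \ref{limit}.

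Let $Y'\subset X'$ be the component attached to $w\in\mW(Y)$. A $T\times\bC^*$-invariant rational function on $Y'$ is a ratio of initial forms of two semi-invariant sections with the same degree, weight and value under $w$. So $\bC(Y')^{T\times\bC^*}$ embeds in the residue field of the restriction of $w$ to $\bC(Y)^T$. If $Y$ is toric, so is $Y'$. Otherwise, by (c), the complexity of $Y'$ is smaller than that of $Y$.
\end{proof}

\section{The vanishing torus}

The components of the limit in Proposition \ref{torus} may have several branches along an orbit. In this section we show that primitivity rules this out.

\begin{proposition}\label{normal}
Let $(X,L)$ be a limit of a primitive maximal degeneration on which a torus $T$ acts with finitely many orbits. Then every component $Y$ of $X$ is normal.
\end{proposition}

\begin{proof}
The generator $\Omega$ of $\omega_X$ is $T$-invariant. So the conductor on $Y^\nu$ is the toric boundary, and $\mX$ is smooth over the base along the open orbit $Y^\circ$. By a \emph{compact orbit} we mean an orbit of the maximal compact subgroup of the torus in question.

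A compact orbit in $Y^\circ$ can be transported to an $n$-torus $\Gamma\subset X_t$. It is homologous to a vanishing torus. Indeed, take a log resolution of $(\mX,X)$ which is an isomorphism near $Y^\circ$. On the strict transform of $Y$ there is a point where $n$ polar divisors of $\Omega$ meet, and these are cut out by lc places of $(\mX,X)$. The monomial valuations at this point are toric. Hence a basis of characters of $Y^\circ$ is given, up to units, by monomials in the local coordinates with exponent matrix in $\mathrm{GL}_n(\bZ)$. So the small torus around the point generates $H_n(Y^\circ,\bZ)$, and its transport is a vanishing torus.

The orbits of $Y^\nu$ and those of $Y$ both correspond to the faces of the moment polytope. Let $O\subset Y$ be an orbit of dimension $d<n$, and let $k$ be the degree of the orbit of $Y^\nu$ over it. We will show that $[\Gamma]$ is divisible by $k$. Then $k=1$ for all $O$, so $Y^\nu\to Y$ is bijective. As $Y$ is seminormal, it is normal.

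\textbf{Step 1.} Lift a basis of characters of $O$ to semi-invariant functions on an invariant affine neighborhood of $O$ in $X$, and extend them to a neighborhood in $\mX$. This gives a retraction $z$ onto $O$ which is equivariant on $X$. Choose a Whitney stratification satisfying Thom's condition for $t$, in which a dense open subset of $O$ is a stratum. Choose a compact orbit $\Theta$ inside this stratum. This is possible because the amoeba of a hypersurface in a torus contains no translate of an open cone.

Let $W$ be the intersection of $X_t\cap z^{-1}(\Theta)$ with a tube of small radius $r$ around $O$, where $0<|t|\ll r$. By Thom's isotopy lemma, $W\to\Theta$ is a fiber bundle. Its fiber $F$ over $x\in\Theta$ is the Milnor fiber at $x$ of the slice $z^{-1}(x)$. This is a Stein manifold of dimension $e=n-d$, so $H_j(F,\bZ)=0$ for $j>e$. By the Serre spectral sequence, intersection with $F$ gives an isomorphism
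\begin{equation}\label{serre}
H_n(W,\bZ)\cong H_e(F,\bZ)^{\pi_1(\Theta)}.
\end{equation}

\textbf{Step 2.} Each component $\beta$ of the slice $X\cap z^{-1}(x)$ through $x$ is the closure of an orbit of the identity component of the stabilizer of $x$. A compact orbit in its open part, close to $x$, transports to a class $\gamma_\beta\in H_e(F,\bZ)$. We claim that these classes agree up to sign.

The slice is Cohen--Macaulay, hence connected in codimension one at $x$. So it suffices to compare two components $\beta,\beta'$ meeting along a divisor through $x$. Along a dense Zariski open subset of this divisor, the family of slices has the local form $uv=t^a$. As in Step 1, this subset contains a compact orbit close to $x$. Over it, $F$ contains a bundle of annuli whose two boundary components represent $\pm\gamma_\beta$ and $\pm\gamma_{\beta'}$. This proves the claim.

Orient the $\gamma_\beta$ so that they all equal one class $\gamma$. The relative form $\Omega/(d\log z_1\wedge\dots\wedge d\log z_d)$ then has the same non-zero period on the corresponding oriented tori in $X$. This form is $T$-invariant, so the stabilizer of $x$ permutes the classes of these tori and respects their orientations. The monodromy along $\Theta$ acts on them through this stabilizer. Hence $\gamma$ is monodromy invariant.

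Finally, take $\Gamma$ to be the transport of a compact orbit of $Y^\circ$ which lies over $\Theta$ and is close to $O$. The fiber of $Y^\circ\to O$ has $k$ connected components, so $\Gamma$ meets $F$ in $k$ tori, each of class $\gamma$. By \eqref{serre}, $[\Gamma]$ is divisible by $k$ in $H_n(W,\bZ)$, and hence in $H_n(X_t,\bZ)$.
\end{proof}

\section{Connectedness}

It remains to pass to a Stanley--Reisner scheme and to apply Theorem \ref{main1}.

\begin{proof}[Proof of Theorem \ref{main2}]
Let $(X,L)$ be a limit as in Proposition \ref{torus}. By Proposition \ref{normal}, all orbit closures $Z\subset X$ are normal toric varieties. The polytopes of the $(Z,L|_Z)$ form a complex $\mP$. Since $X$ is seminormal, $R(X)=\varprojlim R(Z)$. Therefore $R(X)$ has a basis $\theta_p$ indexed by the lattice points of the cone over $\mP$. The restriction of $\theta_p$ to $Z$ is a non-zero multiple of the monomial of $p$ if $p$ lies over the cell of $Z$, and is zero otherwise.

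Replace $L$ by a power and choose a regular unimodular lattice triangulation $\Delta$ of $\mP$. Filter $R(X)$ as in Lemma \ref{subdivision}(2). In the associated graded ring, $\theta_p\theta_q$ is a non-zero multiple of $\theta_{p+q}$ if $p$ and $q$ lie over a common simplex, and is zero otherwise. This is the Stanley--Reisner ring of $\Delta$. So $\bP(\Delta)$ is the central fiber of a test configuration of $(X,L)$.

The scheme $\bP(\Delta)$ is Du Bois, being a union of lc centers of a toric pair. As $X$ is Cohen--Macaulay, so is $\bP(\Delta)$. By Reisner's criterion, the links of the non-empty faces of $\Delta$ are Cohen--Macaulay over $\bQ$. Since $X$ is nodal in codimension one, each $(n-1)$-simplex lies on exactly two $n$-simplices. The form $\Omega$ orients these coherently. Hence $\Delta$ is a homology manifold, and $\bP(\Delta)$ is a limit by Lemmas \ref{subdivision}(3) and \ref{limit}. In particular $X_t$ is slc equivalent to $\bP(\Delta)$. By Theorem \ref{main1}, its class depends only on the PL type of $\Delta$.

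Let $\mX$ now be the family with central fiber $\bP(\Delta)$, over a small disc. It is normal and has a section through a smooth point of the central fiber. Thus $\pi_1(X_t)$ surjects onto $\pi_1(\mX)=\pi_1(\bP(\Delta))$. The moment map $\bP(\Delta)\to|\Delta|$ has a continuous section, so $\pi_1(X_t)$ surjects onto $\pi_1(\Delta)$.

Suppose that $n=3$ and that $X_t$ is simply connected. The vertex links of $\Delta$ are closed surfaces with the rational homology of $\bS^2$. So $\Delta$ is a simply connected closed combinatorial $3$-manifold. By the theorems of Perelman and Moise, it is PL homeomorphic to the boundary of the $4$-simplex. Hence $X_t$ is slc equivalent to $\{x_0x_1x_2x_3x_4=0\}\subset\bP^4$, and so to a smooth quintic.
\end{proof}

\begin{corollary}\label{toric}
Let $X$ be an slc Calabi--Yau variety of dimension $n\geq1$. Assume that $X$ is an anticanonical divisor in a Gorenstein projective toric variety, or a complete intersection in a projective space. Then $X$ is slc equivalent to a smooth hypersurface of degree $n+2$ in $\bP^{n+1}$.
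\end{corollary}

\begin{proof}
In the first case, join $X$ by a pencil to the toric boundary. The latter is $X(\mP)$ for the boundary complex $\mP$ of a polytope. In the second case, join the equations of $X$ linearly to products of disjoint sets of coordinates. These define the Stanley--Reisner scheme of a join of boundaries of simplices. In both cases the members which are slc Calabi--Yau $n$-folds form a flat family over a Zariski open subset of the line, and the complex is a PL $n$-sphere. The assertion now follows from Theorem \ref{PL} and Lemma \ref{subdivision}(3).
\end{proof}

\end{document}
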